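# Point processes associated with the Fock space in several variables: maximal rigidity and a sharp threshold for Palm measures

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study two point processes attached to the Fock space on $\mathbb C^d$, $d\ge2$. The first is the set of common zeros of $d$ independent Gaussian entire functions. We show that it is maximally rigid: the zeros outside a bounded set determine the zeros inside. More precisely, retain each zero independently with probability $s$. If $s>1/d!$, the retained zeros determine all the others, and their reduced Palm measures are mutually singular, even when the orders agree. If $s<1/d!$, no erased zero can be recovered, and the Palm measures of all orders are equivalent. The second process is the determinantal one. We show that it remains a uniqueness set for the Fock space after any finite deletion. The main tool is a general position theorem for stationary sets of zeros.

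## 1. Introduction

### 1.1. Main results

Bufetov and Qiu [BQ] found two types of behaviour among processes associated with Hilbert spaces of holomorphic functions of one variable. For Fock spaces, the process is number rigid, and two Palm measures are equivalent exactly when their orders agree. For Bergman spaces on the disc, all Palm measures are equivalent; this covers the Gaussian zeros of Peres and Virág. We consider the Fock space in several variables.

Let $d\ge2$ and let $\lambda$ be Lebesgue measure on $\mathbb C^d$ divided by $\pi^d$. For $b>0$, let $\mathscr F_b$ be the space of entire functions with
$$\|f\|_b^2=b^d\int|f(z)|^2e^{-b|z|^2}\,d\lambda(z)<\infty .$$
Its reproducing kernel is $e^{bz\cdot\bar w}$. Put $\mathscr F=\mathscr F_1$ and $\mathscr F_+=\bigcap_{b>1}\mathscr F_b$. The subspace of functions vanishing on a set $Y$ is denoted by $\mathscr F_b(Y)$.

#### 1.1.1. The case of Gaussian zeros

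Let $F=(F_1,\dots,F_d)$, where
$$F_j(z)=\sum_{\alpha}\xi_{j,\alpha}\frac{z^\alpha}{\sqrt{\alpha!}}$$
and the $\xi_{j,\alpha}$ are independent standard complex Gaussian variables. The zero set $Z$ of $F$ is a translation-invariant point process of intensity $d!$ with respect to $\lambda$.

Let $Z_s$ be obtained by retaining each point of $Z$ independently with probability $s$. Write $\mathbb P_s$ for its law and $\mathbb P_s^{\mathfrak p}$ for its reduced Palm measure at a tuple $\mathfrak p$. For the empty tuple, $\mathbb P_s^{\mathfrak p}=\mathbb P_s$.

**Theorem 1.1 (Above the threshold).** *Let $1/d!<s\le1$.*

1) *Almost surely, every $f\in\mathscr F_+$ that vanishes at all but finitely many points of $Z_s$ vanishes on the whole of $Z$.*
2) *For every bounded Borel set $B$ there is a Borel map $\Phi_B$ such that $Z=\Phi_B(Z_s\setminus B)$ almost surely.*
3) *For $\ell\ge1$, $k\ge0$ and almost every $(\mathfrak p,\mathfrak q)\in(\mathbb C^d)^\ell\times(\mathbb C^d)^k$, the measures $\mathbb P_s^{\mathfrak p}$ and $\mathbb P_s^{\mathfrak q}$ are mutually singular.*

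The case $s=1$ gives

**Corollary 1.2 (Maximal rigidity).** *For every $d\ge 2$ and every bounded Borel set $B$, the configuration $Z\cap B$ is almost surely a measurable function of $Z\setminus B$.*

**Theorem 1.3 (Below the threshold).** *Let $0<s<1/d!$.*

1) *For every $\ell\ge1$ and almost every $\mathfrak p\in(\mathbb C^d)^\ell$, the measure $\mathbb P_s^{\mathfrak p}$ is equivalent to $\mathbb P_s$.*
2) *For every Borel map $a$ from configurations to $\mathbb C^d$, the event $a(Z_s)\in Z\setminus Z_s$ has probability zero.*

In $\mathbb C^2$, for instance, 51% of the zeros determine the remaining ones, while 49% determine none of them.

*Remark 1.1.* For $d=1$, Ghosh and Peres [GP] proved that the exterior zeros determine the number and the sum of the interior zeros, and nothing more. Corollary 1.2 is therefore a phenomenon of several variables.

Earlier maximally rigid point processes come from a gap in the spectrum [GL], from non-stationary functions of rapid growth [KN], from long-range structure [KL], or from Baire category [Bj]. The process $Z$ is stationary and is a local function of a Gaussian field whose correlations decay like $e^{-|z-w|^2/2}$. We know of no earlier example of this kind. The proof does not use variances of linear statistics.

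#### 1.1.2. The determinantal case

Let $X$ be the determinantal process induced by the projection onto $\mathscr F$. It has intensity $1$. By the solution of the Lyons–Peres conjecture due to Bufetov, Qiu and Shamov [BQS], $X$ is almost surely a uniqueness set for $\mathscr F$.

**Theorem 1.4 (Infinite excess).** *For $d\ge2$, almost surely, no nonzero function in $\mathscr F$ vanishes at all but finitely many points of $X$.*

*Remark 1.2.* By contrast, Bufetov [Bu] showed that the sine process loses the uniqueness property when two particles are removed.

*Remark 1.3.* Two questions at the critical intensity $1$ are not settled here. One is the case $s=1/d!$ of Theorems 1.1 and 1.3. The other is whether $X$ is number rigid, which is the Fock case of a question in [BFQ]. Theorem 1.4 would follow from the equivalence of $X$ with its Palm measures, but we do not prove that equivalence.

### 1.2. A common approach

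The threshold is suggested by algebraic geometry. Generic polynomials $F_1,\dots,F_d$ of degree $n$ have $n^d$ common zeros, and the space of such polynomials has dimension $N\sim n^d/d!$. By the classical general position theorem [ACGH, Ch. III, §1], any $N-d$ of the zeros impose independent conditions, and so determine the others. This is a Cayley–Bacharach property.

Independence can be lost as $n\to\infty$, so this argument does not pass to the limit. Our main technical result, Theorem 3.3, establishes general position directly in infinite volume, with dimension measured per unit volume. We deform $F$ along a path that preserves its law. Dimensions are constant along the path, and this forces the space of interpolation data to be invariant under certain multipliers.

Dimension per unit volume is the Murray–von Neumann dimension, handled by mass transport as in [AL]. The count in §4 is modelled on the area theorem for erasure decoding, see [KK]. Multipliers were used for a related purpose in [BFQ].

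### 1.3. Organization of the paper

Preliminaries are in §2. In §3 we introduce dimension and state Theorem 3.3. Theorems 1.1, 1.3 and 1.4 are proved in §4, §5 and §6. The proof of Theorem 3.3 occupies §7.

## 2. Configurations, Fock spaces and Gaussian zeros

### 2.1. Palm measures

A configuration is a locally finite subset of $\mathbb C^d$, and configurations carry the vague topology. The correlation measure $\rho_\ell$ and the reduced Palm measures of a point process $Y$ are defined by
$$\mathbb E\sum^{*}_{\mathfrak p\subset Y}\varphi(\mathfrak p,Y\setminus\mathfrak p)=\int\rho_\ell(d\mathfrak p)\int\varphi(\mathfrak p,Y')\,\mathbb P^{\mathfrak p}(dY'),\tag{2.1}$$
where the sum runs over ordered $\ell$-tuples of distinct points. For $Z_s$, the Kac–Rice formula shows that $\rho_\ell$ has a positive continuous density off the diagonals. Thus "almost every tuple" refers to Lebesgue measure.

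### 2.2. Fock spaces

The Weyl operators $W_af(z)=f(z-a)e^{bz\cdot\bar a-b|a|^2/2}$ are unitary on $\mathscr F_b$. For a configuration $Y_0$ and $y\in Y_0$, put $n(y)=\#(Y_0\cap B(y,2))$. Then $\sum_{y\in Y_0\cap B(z,1)}n(y)^{-1}\le1$ for every $z$. Cauchy's estimates for $W_{-y}f$ on the unit ball therefore give, for $Y\subset Y_0$,
$$\sum_{y\in Y}\frac{|f(y)|^2e^{-b|y|^2}}{n(y)}\le C_b\|f\|_b^2\qquad(f\in\mathscr F_b),\tag{2.2}$$
$$\sum_{y\in Y}\frac{|\nabla f(y)|^2e^{-|y|^2}}{n(y)}\le C\|f\|_1^2\qquad(f\in\mathscr F(Y)).\tag{2.3}$$
We take $Y_0=Z$, except in §6, where $Y_0=X$.

### 2.3. Gaussian zeros

The law of $F$ is invariant under the Weyl operators with $b=1$. Since $\mathbb E\|F_j\|_b^2<\infty$ for $b>1$, almost surely $F_j\in\mathscr F_+$.

Almost surely the Jacobian matrix $J(y)=DF(y)$ is invertible at every zero. Put $\widehat J(y)=e^{-|y|^2/2}J(y)$. The Kac–Rice formula reads
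$$\mathbb E\sum_{y\in Z\cap A}\varphi(\widehat J(y))=\lambda(A)\,\mathbb E\big[|\det\Gamma|^2\varphi(\Gamma)\big],\tag{2.4}$$
where $\Gamma$ is a $d\times d$ matrix of independent standard complex Gaussians. Taking $\varphi=1$ gives the intensity $d!$.

To construct the thinnings, take an independent Poisson process $\Pi$ on $\mathbb C^d\times[0,\infty)\times[0,1]$ with Lebesgue intensity. Surround each $y\in Z$ by the open ball of radius $\min(1,\frac12\operatorname{dist}(y,Z\setminus\{y\}))$. Among the points of $\Pi$ above this ball, choose the one with the smallest second coordinate, and let $U_y$ be its third coordinate. Given $F$, the marks $U_y$ are independent and uniform. We set $Z_s=\{y\in Z:U_y\le s\}$.

Let $\theta_a$ act on $F$ by $W_a$ and on $\Pi$ by translation. These maps preserve the probability. They are mixing, because $W_a\to0$ weakly as $|a|\to\infty$. Hence invariant events are trivial.

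## 3. Dimension and general position

### 3.1. Dimension of equivariant subspaces

A random set $Y$ is *equivariant* if it is a Borel function of the sample and $Y\circ\theta_a=Y+a$. Its intensity with respect to $\lambda$ is denoted by $\operatorname{dens}Y$.

We use the Hilbert spaces $\ell^2(Y)$ and $L^2(\mathbb C^d,\lambda;\mathbb C^m)$. The space $\mathscr F_b$ is embedded in $L^2$ by $f\mapsto b^{d/2}fe^{-b|z|^2/2}$. On each of these spaces, $\theta_a$ is accompanied by a unitary operator that translates by $a$ and multiplies by a unimodular function. Measurable random subspaces and operators are called equivariant if they respect these unitaries.

Let $Q$ be the unit cube. For an equivariant closed subspace $V$ with orthogonal projection $P_V$, define
$$\operatorname{Dim}V=\lambda(Q)^{-1}\,\mathbb E\operatorname{tr}(\chi_QP_V\chi_Q).$$
This quantity is additive over orthogonal sums and vanishes only if $V=0$ almost surely. So nested subspaces of the same finite dimension coincide. We have $\operatorname{Dim}\ell^2(Y)=\operatorname{dens}Y$. If $V\subset\mathscr F_b$ has reproducing kernel $K_V$, then for every $z$
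$$\operatorname{Dim}V=b^d\,\mathbb E K_V(z,z)e^{-b|z|^2}.\tag{3.1}$$
In particular, $\operatorname{Dim}\mathscr F_b=b^d$.

If a measure $\mu$ on $\mathbb C^d\times\mathbb C^d$ is invariant under diagonal translations, then tiling by cubes gives the mass transport identity
$$\mu(Q\times\mathbb C^d)=\mu(\mathbb C^d\times Q).\tag{3.2}$$

**Lemma 3.1.** *If $T$ is a bounded equivariant operator defined on $V$, then $\operatorname{Dim}V=\operatorname{Dim}\ker T+\operatorname{Dim}\overline{TV}$.*

*Proof.* The partial isometry $U$ in the polar decomposition of $T$ is equivariant. Apply (3.2) to $\mu(A\times A')=\mathbb E\|\chi_{A'}U\chi_A\|_{HS}^2$. The two sides are $\lambda(Q)$ times the dimensions of $V\ominus\ker T$ and $\overline{TV}$. ∎

Fix an equivariant weight $w$ on $Y_0$ with $0<w\le n^{-1/2}$. For an equivariant set $Y\subset Y_0$, define
$$T_Y^b:\mathscr F_b\to\ell^2(Y),\qquad T_Y^bf(y)=w(y)f(y)e^{-b|y|^2/2}.$$
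This operator is bounded by (2.2), and its kernel is $\mathscr F_b(Y)$.

**Lemma 3.2.** *We have $\operatorname{Dim}\mathscr F_b(Y)\ge b^d-\operatorname{dens}Y$, with equality if and only if $T_Y^b$ almost surely has dense range. Equality for $b=1$ implies equality for all $b>1$.*

*Proof.* The first statement follows from Lemma 3.1. For $f\in\mathscr F$, we obtain $T_Y^bf$ from $T_Y^1f$ by multiplying by $e^{-(b-1)|y|^2/2}$. This multiplication is bounded and has dense range. ∎

### 3.2. Statement of the main technical result

**Theorem 3.3 (General position).** *Let $Y\subset Z$ be an equivariant Borel function of $(F,\Pi)$. Then*
$$\operatorname{Dim}\mathscr F(Y)=\max(0,\,1-\operatorname{dens}Y).$$
*In particular, $Y$ is almost surely a uniqueness set for $\mathscr F$ if and only if $\operatorname{dens}Y\ge1$.*

## 4. Case $s>1/d!$

*Proof of Theorem 1.1.* For $b>1$, let $D_b$ be the set of $x\in Z$ for which some $f\in\mathscr F_b$ vanishes on $Z_s\setminus\{x\}$ but not at $x$. Let $r<1/d!$. Theorem 3.3 and Lemma 3.2 give
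$$\operatorname{Dim}\mathscr F_b(Z_r)=b^d-r\,d!.$$

Restrict $T^b_{Z_s\setminus Z_r}$ to $\mathscr F_b(Z_r)$. Its range contains $\delta_x$ for every $x\in D_b\cap(Z_s\setminus Z_r)$. Whether $x$ belongs to $D_b$ does not depend on the mark $U_x$, so this set has intensity $(s-r)\operatorname{dens}D_b$. By Lemma 3.1,
$$(s-r)\operatorname{dens}D_b\le b^d-r\,d!.$$
Letting $r\uparrow1/d!$, we obtain
$$\operatorname{dens}D_b\le\frac{b^d-1}{s-1/d!}.$$
Hence $\bigcap_{b>1}D_b$ is almost surely empty.

1) Suppose that $f\in\mathscr F_+$ vanishes on $Z_s$ outside a finite set $A$, and that $f(x)\ne0$ for some $x\in Z$. Multiply $f$ by a polynomial that vanishes on $A\setminus\{x\}$ but not at $x$. The product lies in $\mathscr F_+$, so $x\in D_b$ for all $b>1$. This almost surely does not happen.

2) Let $(F,\Pi)$ and $(F',\Pi')$ be conditionally independent copies given $Z_s\setminus B$. The functions $F'_j\in\mathscr F_+$ vanish on $Z_s\setminus B$, so $Z\subset Z'$ by 1). By symmetry, $Z=Z'$. The conditional law of $Z$ is therefore a Dirac mass.

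3) Let $B$ be a ball. By (2.1), for almost every $\mathfrak p\in B^\ell$ the event
$$\{Y:\ p_1\in\Phi_B(Y\setminus B)\}$$
has $\mathbb P_s^{\mathfrak p}$-probability one. For each $\mathfrak q$ it has $\mathbb P_s^{\mathfrak q}$-probability zero for almost every $p_1$, because $\Phi_B$ takes countable values as subsets of $\mathbb C^d$. Now let $B$ increase to $\mathbb C^d$. ∎

## 5. Case $s<1/d!$

In this section $Y=Z_s$, and $K$ is the reproducing kernel of $\mathscr F(Y)$. By Theorem 3.3 and (3.1),
$$\mathbb EK(z,z)=(1-s\,d!)\,e^{|z|^2}.\tag{5.1}$$

### 5.1. Erased zeros impose independent conditions

**Lemma 5.1.** *Almost surely, the evaluations at the points of any finite subset of $Z\setminus Y$ are linearly independent on $\mathscr F(Y)$.*

*Proof.* Let $Y'$ be the set of points of $Z$ at which all functions of $\mathscr F(Y)$ vanish. Then $Y'\supset Y$, and $\mathscr F(Y')=\mathscr F(Y)$ has positive dimension. Theorem 3.3 gives $\operatorname{dens}Y'=\operatorname{dens}Y$, so $Y'=Y$ almost surely.

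Given $F$, the law of $Y$ is a product measure, and its null sets are preserved by finite changes. Hence, almost surely, for every finite $A\subset Z\setminus Y$ and every $x\in A$, some function in $\mathscr F(Y\cup(A\setminus\{x\}))$ is nonzero at $x$. ∎

### 5.2. A conditional Cameron–Martin theorem

For $\mathfrak a=(a_1,\dots,a_\ell)$ and $u=(u_1,\dots,u_\ell)$ in $(\mathbb C^d)^\ell$, put
$$g_u=\sum_{j=1}^\ell K(\cdot,a_j)\,u_j\in\mathscr F(Y)^d.$$

**Proposition 5.2.** *For all $\mathfrak a$ and $u$, the laws of $(Y,F)$ and $(Y,F+g_u)$ are equivalent.*

*Proof.* **Step 1: polynomial approximation.** Let $\mathscr P_n$ be the space of polynomials of degree at most $n$, with the norm $\|\cdot\|_{(n)}$ whose reproducing kernel is
$$\Big(1+\frac{z\cdot\bar w}{n}\Big)^n=\sum_{|\alpha|\le n}c_{n,\alpha}^2\frac{z^\alpha\bar w^\alpha}{\alpha!}.$$
Here $0<c_{n,\alpha}\le1$ and $c_{n,\alpha}\to1$. In particular, $\|f\|_1\le\|f\|_{(n)}$. Put $N_n=\dim\mathscr P_n\sim n^d/d!$.

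Define $F^n$ by inserting the factors $c_{n,\alpha}$ into the series for $F$. Almost surely $F^n$ has $n^d$ zeros. Let $Y_n$ be their thinning by the rule of §2.3. Then $(Y_n,F^n)\to(Y,F)$ almost surely, the maps converging locally uniformly.

Let $K^n$ be the reproducing kernel of $\{f\in\mathscr P_n:f|_{Y_n}=0\}$. Unit vectors of these spaces have weak limit points in the unit ball of $\mathscr F(Y)$. Hence
$$\limsup_n K^n(z,z)\le K(z,z).$$

The model is invariant under $U(d+1)$ acting on projective space. The ratio $K^n(z,z)/(1+|z|^2/n)^n$ therefore has expectation independent of $z$. Its average over projective space is the dimension of the subspace divided by $N_n$, which is at least $1-\#Y_n/N_n$. By (5.1),
$$\liminf_n\mathbb EK^n(z,z)\ge\mathbb EK(z,z).$$

The kernels are bounded by $e^{|z|^2}$ on the diagonal, so $K^n(z,z)\to K(z,z)$ in $L^1$. They form a normal family in $(z,\bar w)$, and a limit is determined by its diagonal. Thus $K^n\to K$ locally uniformly, in probability.

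**Step 2: the conditional law.** The classical general position theorem states that a general hyperplane meets an irreducible nondegenerate curve in $\mathbb P^r$ in points any $r$ of which are linearly independent [ACGH, Ch. III, §1].

Apply it to the smooth connected complete intersection $\{F_1^n=\dots=F^n_{d-1}=0\}\subset\mathbb P^d$, embedded by forms of degree $n$. Here $r=N_n-d$. We find that, almost surely, any $N_n-d$ zeros of $F^n$ impose independent conditions on $\mathscr P_n$.

The event $\#Y_n\le N_n-d$ has probability tending to one. The probability of retaining a given $m$-element set of zeros is $s^m(1-s)^{n^d-m}$, which does not depend on $F^n$. On that event, the Kac–Rice formula therefore shows that the conditional law of $F^n$ given $Y_n$ lives on $\{f\in\mathscr P_n:f|_{Y_n}=0\}^d$, with density proportional to
$$|H(\Phi)|^2e^{-\|\Phi\|_{(n)}^2},\qquad H(\Phi)=\prod_{y\in Y_n}\det D\Phi(y).$$

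**Step 3: entropy.** Let $g$ belong to this space, and let $\Phi$ have the above density. The polynomial $H$ is homogeneous, so the density is invariant under $\Phi\mapsto e^{i\vartheta}\Phi$. Consequently $\mathbb E\langle\Phi,g\rangle=0$. By subharmonicity,
$$\mathbb E\log|H(\Phi-g)|=\mathbb E\int_0^{2\pi}\log|H(\Phi-e^{i\vartheta}g)|\,\frac{d\vartheta}{2\pi}\ge\mathbb E\log|H(\Phi)|.$$
The relative entropy of the law of $\Phi$ with respect to that of $\Phi+g$ is thus at most $\|g\|_{(n)}^2$.

Take $g^n=\sum_jK^n(\cdot,a_j)u_j$ when $\#Y_n\le N_n-d$, and $g^n=0$ otherwise. Then $\|g^n\|_{(n)}\le\sum_j|u_j|e^{|a_j|^2/2}$, and $g^n\to g_u$ locally uniformly in probability.

Relative entropy is jointly lower semicontinuous under weak convergence. So the law of $(Y,F)$ has finite relative entropy, and is absolutely continuous, with respect to that of $(Y,F+g_u)$. Applying this to $-u$ and shifting by $g_u$ gives the reverse relation. ∎

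### 5.3. Proof of Theorem 1.3

Let $\mu_Y$ be the conditional law of $F$ given $Y$. For a Borel set $A\subset(\mathbb C^d)^\ell$, let $\kappa_Y(A)$ be the conditional expectation of the number of tuples of distinct points of $Z\setminus Y$ that lie in $A$.

**Claim.** *Almost surely, $\kappa_Y$ is equivalent to Lebesgue measure.*

Let $\mathfrak a$ range over tuples with rational coordinates. Integrate Proposition 5.2 against a standard Gaussian $u$. Almost surely, for each $\mathfrak a$, the measure $\mu_Y$ is equivalent to the conditional law of $F+g_u$, with $u$ independent and Gaussian.

Set
$$O_{\mathfrak a}=\{\mathfrak p:\ \det[K(p_i,a_j)]_{i,j}\ne0\}.$$
This set is either empty, or open, connected and of full measure. Its tuples consist of distinct points outside $Y$. By Lemma 5.1, every tuple of distinct erased zeros lies in some $O_{\mathfrak a}$.

For $\mathfrak p\in O_{\mathfrak a}$, the map $F+g_u$ vanishes at $p_1,\dots,p_\ell$ exactly when $u$ equals
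$$\Psi_{F,\mathfrak a}(\mathfrak p)=-[K(p_i,a_j)]^{-1}\big(F(p_i)\big)_i .$$
The map $\Psi_{F,\mathfrak a}:O_{\mathfrak a}\to(\mathbb C^d)^\ell$ is holomorphic. For a Borel set $A\subset O_{\mathfrak a}$, we conclude that
$$\kappa_Y(A)=0\iff\Psi_{F,\mathfrak a}(A)\text{ is Lebesgue null for }\mu_Y\text{-almost every }F.\tag{5.2}$$

Holomorphic maps between spaces of equal dimension send null sets to null sets. So $\kappa_Y$ is absolutely continuous.

Conversely, almost every $F$ has a tuple $\mathfrak p$ of distinct erased zeros, lying in some $O_{\mathfrak a}$. At this tuple the differential of $\Psi_{F,\mathfrak a}$ is invertible, because the matrices $J(p_i)$ are. So for some $\mathfrak a$, and for a set of $F$ of positive $\mu_Y$-measure, the Jacobian of $\Psi_{F,\mathfrak a}$ is nonzero almost everywhere. Such a map sends sets of positive measure to sets of positive measure. By (5.2), the Claim follows.

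Assertion 2) holds because $\kappa_Y$ has no atoms when $\ell=1$. For assertion 1), switching the status of $\ell$ zeros from retained to erased gives
$$\mathbb E\sum^*_{\mathfrak p\subset Y}\varphi(\mathfrak p,Y\setminus\mathfrak p)=\Big(\frac{s}{1-s}\Big)^{\ell}\,\mathbb E\int\varphi(\mathfrak p,Y)\,\kappa_Y(d\mathfrak p).$$
By (2.1) and the Claim, the measure $\rho_\ell(d\mathfrak p)\,\mathbb P_s^{\mathfrak p}(dY)$ is equivalent to $\lambda^{\otimes\ell}\otimes\mathbb P_s$. Disintegration over $\mathfrak p$ completes the proof. ∎

## 6. The determinantal case

Here the $\theta_a$ are the translations of $X$. We use two results of [BQS].

- Almost surely $\mathscr F(X)=0$.
- For a ball $B$, the conditional law of $X\cap B$ given $X\setminus B$ is determinantal, with a trace class kernel on $L^2(B)$. In particular, its correlation measures are absolutely continuous.

**Lemma 6.1.** *Almost surely, no nonzero function $h=f_0+z_1f_1+\dots+z_df_d$ with $f_j\in\mathscr F$ vanishes on $X$.*

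*Proof.* Since $\operatorname{dens}X=1$ and $\mathscr F(X)=0$, Lemma 3.2 gives $\operatorname{Dim}\mathscr F_b(X)=b^d-1$ for $b>1$. By (3.1), the reproducing kernel $K_b$ of this space satisfies
$$\mathbb EK_b(z,z)e^{-b|z|^2}\le d(b-1).$$
Fix a sequence $b\downarrow1$. By Fatou's lemma, almost surely $\liminf K_b(z,z)/(b-1)<\infty$ for all $z$ in a countable dense set.

On the other hand, dominated convergence gives
$$(b-1)\|h\|_b^2\le b^d\int(b-1)(1+|z|^2)e^{-(b-1)|z|^2}\sum_j|f_j|^2e^{-|z|^2}\,d\lambda\longrightarrow0.$$
If $h$ vanishes on $X$, then $|h(z)|^2\le K_b(z,z)\|h\|_b^2$. So $h$ vanishes on the dense set, and $h=0$. ∎

**Lemma 6.2.** *If $V$ is a space of entire functions of finite dimension $n$, then*
$$\dim(V+z_1V+z_2V)\ge n+\sqrt n.$$

*Proof.* Order multi-indices by degree and then lexicographically. The smallest exponents in the Taylor series of the nonzero elements of $V$ form a set $A$ of cardinality $n$. The corresponding set for the larger space contains $A\cup(A+e_1)\cup(A+e_2)$.

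Let $l_j$ be the number of lines parallel to $e_j$ that meet $A$. Then $\#((A+e_j)\setminus A)\ge l_j$. A point is determined by the two lines through it, so $n\le l_1l_2$. ∎

*Proof of Theorem 1.4.* Let $B$ be a centred ball of integer radius. Put $V=\mathscr F(X\setminus B)$, $n=\dim V$ and $m=\#(X\cap B)$. By Lemma 6.1, restriction to $X\cap B$ is injective on $V+z_1V+z_2V$. Hence $n$ is finite, and
$$n+\sqrt n\le m.\tag{6.1}$$

The space $V$ is determined by $X\setminus B$. Lebesgue almost every $j$-tuple imposes $\min(j,n)$ independent conditions on $V$. By the absolute continuity recalled above, almost surely every $j$-tuple of distinct points of $X\cap B$ does so.

Suppose now that a nonzero $f\in\mathscr F$ vanishes at all but $k$ points of $X$. For all large $B$, the function $f$ lies in $V$ and vanishes at $m-k$ points of $X\cap B$. This forces $n>m-k$. By (6.1), $\sqrt n<k$, and so $m<k+k^2$. This is impossible, since $m\to\infty$ as $B$ grows. ∎

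## 7. Proof of Theorem 3.3

The argument has three steps.

1. Functions vanishing on an equivariant set of zeros can follow these zeros, to first order, when $F$ is deformed.
2. Consequently, they vanish to second order at every point involved in a linear dependence.
3. Such multiple vanishing cannot survive the deformation.

### 7.1. First-order deformations

Let $G$ be an independent copy of $F$, on which $\theta_a$ also acts by $W_a$. For $y\in Z$, put
$$v(y)=-J(y)^{-1}G(y).$$
Let $k:Z\to\{0,1,2,\dots\}$ be an equivariant Borel function of $(F,\Pi)$, and set
$$V=\{f\in\mathscr F:\ \operatorname{ord}_yf\ge k(y)\text{ for all }y\in Z\}.$$

**Proposition 7.1.** *Almost surely, for a dense set of $f\in V$ there exists $g\in\mathscr F$ such that*
$$\operatorname{ord}_y\big(g+\partial_{v(y)}f\big)\ge k(y)\qquad\text{for all }y\in Z.\tag{7.1}$$

*Proof.* The map $F_t=F\cos t+G\sin t$ has the law of $F$. Let $k_t$ and $V_t$ be the objects built from $(F_t,\Pi)$. Then $\operatorname{Dim}V_t=\operatorname{Dim}V=:D$. For $t\ne0$, Lemma 3.1 shows that
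$$E_t=\{(f,g)\in\mathscr F\oplus\mathscr F:\ f\in V,\ f+tg\in V_t\}$$
has dimension $2D$.

Let $E_0$ be the closed space of pairs $(f,g)$ with $f\in V$ that satisfy (7.1). It is equivariant. Indeed, differentiating the exponential factor in $W_af$ produces a multiple of $W_af$, which already vanishes to the required order.

As $t\to0$, the pair $(F_t,\Pi)$ converges to $(F,\Pi)$ and keeps the same law. By Lusin's theorem, every Borel function of this pair with values in a Polish space converges in probability. Apply this to the marked configuration $\{(y,k_t(y)):F_t(y)=0\}$, and choose $t_n\to0$ along which the convergence is almost sure.

Then each $y\in Z$ is the limit of zeros $y_n$ of $F_{t_n}$ with $k_{t_n}(y_n)=k(y)$ for large $n$. By the implicit function theorem,
$$y_n=y+t_nv(y)+o(t_n).$$

Suppose that $(f_n,g_n)\in E_{t_n}$ converges weakly, hence locally uniformly, to $(f,g)$ along a subsequence. Then $f\in V$, and for $|\alpha|<k(y)$,
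$$0=\frac{\partial^\alpha(f_n+t_ng_n)(y_n)-\partial^\alpha f_n(y)}{t_n}\longrightarrow\partial^\alpha\big(g+\partial_{v(y)}f\big)(y).$$
So $(f,g)\in E_0$.

Apply this to the vectors $P_{E_{t_n}}e$, for a fixed $e\in\mathscr F\oplus\mathscr F$. Since $\|P_{E_{t_n}}e\|^2=\langle P_{E_{t_n}}e,e\rangle$, we get
$$\limsup_n\|P_{E_{t_n}}e\|\le\|P_{E_0}e\|.$$
The constant function $1$ is the reproducing kernel at the origin. Thus, for equivariant $E\subset\mathscr F\oplus\mathscr F$,
$$\operatorname{Dim}E=\mathbb E\|P_E(1,0)\|^2+\mathbb E\|P_E(0,1)\|^2.$$
The reverse Fatou lemma now yields $\operatorname{Dim}E_0\ge2D$.

The map $(f,g)\mapsto f$ from $E_0$ to $V$ has kernel $0\oplus V$, of dimension $D$. By Lemma 3.1, the closure of its range has dimension at least $D$. It therefore equals $V$. ∎

### 7.2. Dependent points are multiple zeros

From now on we use the weight
$$w(y)=n(y)^{-1/2}\big(1+\|\widehat J(y)^{-1}\|\big)^{-1}.$$
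For an equivariant $Y\subset Z$ depending on $(F,\Pi)$, let $R_Y$ be the closure of $T_Y^1\mathscr F$ in $\ell^2(Y)$. Put
$$S(Y)=\{y\in Y:\ \delta_y\notin R_Y\}.$$
This is the union of the supports of the vectors in $R_Y^\perp$. It is equivariant. It is Borel because the distance from $\delta_y$ to $R_Y$ is an infimum over countably many polynomials.

**Proposition 7.2.** *Almost surely, $\nabla f(y)=0$ for all $f\in\mathscr F(Y)$ and all $y\in S(Y)$.*

*Proof.* For $f\in\mathscr F(Y)$ and $y\in Y$, consider the row vector
$$m_f(y)=\nabla f(y)\,J(y)^{-1},$$
with components $m_{f,j}(y)$. By (2.3) and the choice of $w$,
$$\sum_{y\in Y}w(y)^2|m_f(y)|^2\le C\|f\|_1^2.\tag{7.2}$$

**Step 1: invariance of $R_Y$.** Fix a typical $(F,\Pi)$ and a vector $c\in R_Y^\perp$. Put $\widehat G(y)=e^{-|y|^2/2}G(y)$. Since $\mathbb E|\widehat G(y)|^2=d$, we have $\sum_y|c_y|^2|\widehat G(y)|^2<\infty$ for almost every $G$. By (7.2), the functional
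$$\Lambda(f)=\sum_{y\in Y}\bar c_y\,w(y)\,m_f(y)\widehat G(y)$$
is then bounded on $\mathscr F(Y)$.

Apply Proposition 7.1 with $k=\chi_Y$. For a dense set of $f$ there is $g\in\mathscr F$ with $g(y)=m_f(y)G(y)$ on $Y$. For these $f$,
$$\Lambda(f)=\langle T_Y^1g,c\rangle=0.$$
Hence $\Lambda=0$ for almost every $G$.

Fix $f$, multiply $\Lambda(f)$ by $\overline{G_j(z)}$, and take the expectation over $G$. The sum may be integrated term by term, because $\sum_y|c_y|w(y)|m_f(y)|<\infty$. Writing $e_z(y)=e^{y\cdot\bar z}$, we obtain
$$\langle m_{f,j}\,T_Y^1e_z,\;c\rangle=0.$$
The functions $e_z$ span a dense subspace of $\mathscr F$, and $c\in R_Y^\perp$ was arbitrary. Thus
$$m_{f,j}R_Y\subset R_Y\qquad\text{whenever }m_{f,j}\text{ is bounded.}\tag{7.3}$$

**Step 2: multipliers that tend to zero.** Let $K$ be the reproducing kernel of $\mathscr F(Y)$. The measure
$$\mu(A\times A')=\mathbb E\sum_{y\in Y\cap A}\int_{A'}|m_{K(\cdot,z)}(y)|^2e^{-|z|^2}\,d\lambda(z)$$
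is invariant under diagonal translations.

If $f(y)=0$ and $\|f\|_1\le1$, then $|\partial_jf(y)|^2\le e^{|y|^2}$, as one sees by considering $W_{-y}f$. By the reproducing property, for $y\in Y$,
$$\int|\partial_{y_j}K(y,z)|^2e^{-|z|^2}\,d\lambda(z)\le e^{|y|^2}.$$
Using (2.4), we find
$$\mu(Q\times\mathbb C^d)\le d\,\lambda(Q)\,\mathbb E\big[|\det\Gamma|^2\,\|\Gamma^{-1}\|^2\big]<\infty,$$
since the entries of $(\det\Gamma)\Gamma^{-1}$ are polynomials in those of $\Gamma$.

By (3.2), almost surely $m_{K(\cdot,z)}$ is square summable on $Y$ for almost every $z$. The corresponding functions $K(\cdot,z)$ span a dense subspace of $\mathscr F(Y)$.

**Step 3: localization.** Let $m=m_{f,j}$ for one of these functions $f$, and suppose that $m(y)\ne0$. Since $m$ tends to zero at infinity, the set $A=\{y'\in Y:m(y')=m(y)\}$ is finite.

Choose a polynomial $q$ that equals $1$ at $m(y)$ and vanishes at the finitely many other values of $m$ of modulus at least $|m(y)|$. Then
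$$q(m)\,\big(m/m(y)\big)^N\longrightarrow\chi_A\qquad\text{uniformly on }Y\text{ as }N\to\infty.$$
By (7.3), $\chi_AR_Y\subset R_Y$. Polynomials interpolate arbitrary values on $A$, so $\delta_y\in R_Y$.

Therefore $m_f(y)=0$ for $y\in S(Y)$. By density this holds for all $f\in\mathscr F(Y)$. Since $J(y)$ is invertible, $\nabla f(y)=0$. ∎

### 7.3. Conclusion of the proof

The event $\mathscr F(Y)=0$ is invariant, so it has probability zero or one. If it has probability one, Lemma 3.2 gives $\operatorname{dens}Y\ge1$, and the theorem holds.

Assume that $\mathscr F(Y)\ne0$ almost surely. By Lemma 3.2, it suffices to prove that $S=S(Y)$ is almost surely empty.

Every vector of $R_Y^\perp$ is supported on $S$. Hence $R_S^\perp=R_Y^\perp$ and $S(S)=S$. Define
$$k(y)=\min\{\operatorname{ord}_yf:\ f\in\mathscr F(S)\}\quad(y\in S),\qquad k(y)=0\quad(y\in Z\setminus S).$$
These orders are finite, because $\mathscr F(S)\supset\mathscr F(Y)\ne0$. They can be read from the reproducing kernel of $\mathscr F(S)$, so $k$ is Borel and equivariant. Proposition 7.2, applied to $S$, gives $k\ge2$ on $S$.

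Apply Proposition 7.1 to this $k$, for which $V=\mathscr F(S)$. Let $(f,g)$ satisfy (7.1) with $f\in V$. At each $y\in S$, the function $\partial_{v(y)}f$ has order at least $k(y)-1\ge1$. So $g$ vanishes on $S$, that is, $g\in V$. Now (7.1) reduces to
$$\operatorname{ord}_y\partial_{v(y)}f\ge k(y)\qquad(y\in S).\tag{7.4}$$
This condition is closed in $f$. It therefore holds almost surely for every $f\in V$.

Fix a typical $(F,\Pi)$ and suppose that $S$ contains a point $y$. Choose $f\in V$ of order exactly $k(y)$ at $y$, and let $P$ be the lowest homogeneous term of its Taylor series there. By (7.4), $\partial_{v(y)}P=0$ for almost every $G$.

Since $P$ is not constant, the vectors $v$ with $\partial_vP=0$ form a proper subspace of $\mathbb C^d$. But $v(y)=-J(y)^{-1}G(y)$ is a nondegenerate Gaussian vector. This contradiction shows that $S$ is empty, and proves Theorem 3.3. ∎
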